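\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
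\newcommand{\sG}{\mathsf G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Extremal Eigenvectors of One-Dimensional Random Band Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be the $N\times N$ periodic Gaussian block band matrix of Yau and Yin, with band width $W$. Assuming only $W^2/N\to\infty$, we prove the following for the eigenvectors with eigenvalues in $[-E_*,E_*]\subset(-2,2)$. (i) The largest squared entry is $(1+o(1))N^{-1}g\theta^2/\cos^2\theta$ in probability, where $g=\frac43(4-E_*^2)W^2/N$ and $g\theta(2\tan\theta-\theta)=2\log N$. (ii) Replacing $2\log N$ by $(2+D)\log N$ gives the level that is exceeded with probability $N^{-D+o(1)}$. (iii) The extremal eigenvector has an explicit limit shape. For $W^2\ll N\log N$ it is localized on $o(N)$ sites. (iv) The largest block mass has explicit asymptotics, and all these eigenvectors are simultaneously equidistributed over the blocks if and only if $W^2\gg N\log N$.
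\end{abstract}

\tableofcontents

\section{Introduction}

Random band matrices are among the simplest models with a transition between extended states and the localized states discovered by Anderson \cite{An}. In one dimension, Fyodorov and Mirlin \cite{FM91} predicted the following for a matrix of size $N$ and band width $W$.
\begin{enumerate}
\item[(i)] If $W^2\gg N$, bulk eigenvectors spread over the whole system and the local spectrum is that of the Gaussian unitary ensemble.
\item[(ii)] If $W^2\ll N$, they occupy about $W^2$ sites and the local spectrum is Poisson.
\end{enumerate}

Yau and Yin \cite{YY} proved (i) for a Gaussian block model with $W\ge N^{1/2+c}$. Their delocalization theorem states that, for all fixed $\eps,D>0$,
\begin{equation}\label{YYthm}
\P\Big(\max_{k\ \mathrm{in\ the\ bulk}}\|\psi_k\|_\infty^2\ge N^{-1+\eps}\Big)\le N^{-D}.
\end{equation}
Erd\H{o}s and Riabov \cite{ER} extended it to general profiles and entries, and Yang and Yin \cite{YaYi} extended it towards the spectral edges. Under the sole condition $W^2/N\to\infty$, Ghosal and Remy \cite{GR} proved quantum unique ergodicity in mean square for an eigenvector of prescribed rank. They also constructed the limit at $W^2\asymp N$. For (ii), see Drogin \cite{Dr} and Fan and Zou \cite{FZ}.

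In this paper we find the best possible threshold in \eqref{YYthm}, up to a factor $1+o(1)$, for every $D$ and in the whole range $W^2/N\to\infty$. For complex Wigner matrices the largest squared entry is asymptotic to $2N^{-1}\log N$; see Benigni and Lopatto \cite{BL} and Osman \cite{Os}. For band matrices this value is correct exactly when $W^2\gg N\log N$. Below this second threshold the maximum is attained by an eigenvector with a nonconstant envelope, which we identify. If $N\ll W^2\ll N\log N$, a typical bulk eigenvector is flat, but the extremal one is localized on the scale $W^2/\log N$.

In physics such states are called prelocalized or anomalously localized. Within the nonlinear $\sigma$-model, the averaged law of one eigenvector entry was computed by Fyodorov and Mirlin \cite{FM94}. Its tail and the corresponding envelope were derived from a Liouville equation by Fal'ko and Efetov \cite{FE}, following Muzykantskii and Khmelnitskii \cite{MK}; see the review \cite{Mi}. Our rate function and limit shape are the periodic form of those predictions. An averaged tail only bounds the maximum from above. We prove the tail bound for the matrix model, and we show that a typical matrix has as many anomalous states as the average suggests.

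The upper bound starts from the Kac--Rice formula for one eigenpair. Coarea formulas of this kind also appear in \cite{GR,Os}. We write the Jacobian as an integral over $2\times2$ unitary matrices, using the fermionic case of superbosonization \cite{LSZ}; for supersymmetric methods in block band models see \cite{BE,SS}. The conditioning in the Kac--Rice formula gives the remaining determinant an exact gradient structure. This makes Laplace's method work as soon as $W^2\gg N$.

For the lower bound we use a switching argument, in the spirit of those for random graphs. A random perturbation of rank two plants one anomalous eigenvector in a typical matrix. We compute its cost, and we show that it creates few other anomalous eigenvectors. The last step needs a bound on overlaps at two different energies, which we derive from the loop estimates of \cite{YY}. Related decorrelation bounds are proved in \cite{CEHK} for deformed Wigner matrices and in \cite{ER} for $W\ge N^{1/2+c}$.

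The proofs use Gaussian entries in an essential way. We do not treat other distributions, the range $W^2=O(N)$, or the fluctuations of the maximum.

\section{The model and main results}

\subsection{Band matrix model}

Let $N=WL$ with $L\ge3$. Split the coordinates into blocks $\mathcal I_a$, $a\in\mathbb Z_L$, of size $W$, and let $P_a$ be the projection onto $\mathcal I_a$. Put $S_{ab}=\frac13\one(|a-b|\le1)$, with the periodic distance. The Hermitian matrix $H$ has independent centered Gaussian entries on and above the diagonal, complex off the diagonal, with
\[
\E|H_{xy}|^2=S_{ab}/W,\qquad x\in\mathcal I_a,\ y\in\mathcal I_b .
\]
This is the model of \cite{YY}. Throughout the paper we assume
\begin{equation}\label{cond}
W^2/N=W/L\to\infty .
\end{equation}
We write $\lambda_k$ and $\psi_k$ for the eigenvalues and normalized eigenvectors, and $q_a(k)=\|P_a\psi_k\|^2$ for the \emph{block masses}. Almost surely the spectrum is simple and all block masses are positive. The law of $H$ is invariant under translations of $\mathbb Z_L$. It is also invariant under conjugation by block diagonal unitary matrices, which we call \emph{gauge invariance}.

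As in \cite{YY}, $X\prec Z$ means that for all fixed $\eps,D>0$, with probability at least $1-N^{-D}$, we have $|X|\le N^\eps Z$ for all values of the parameters. The \emph{bulk} is any fixed compact subset of $(-2,2)$. The constants $c,C$ do not depend on $W$ or $L$.

\subsection{Main results}

Fix a compact interval $J\subset(-2,2)$ of positive length, and let $E_*$ be a point of $J$ of largest modulus. The setting of \cite{YY} is $J=[-2+\kappa,2-\kappa]$. Put
\[
g=\frac43(4-E_*^2)\frac{W^2}{N}.
\]
For $0<\theta<\pi/2$ define the increasing functions
\begin{equation}\label{spI}
s=\frac{2\theta}{\sin2\theta},\qquad p=g\theta\tan\theta,\qquad I=g\theta(\tan\theta-\theta),\qquad Y=ps=\frac{g\theta^2}{\cos^2\theta}.
\end{equation}
They satisfy
\begin{equation}\label{diff}
0<I<p,\qquad dI=p\,d\log s,\qquad d(p+I)=p\,d\log Y .
\end{equation}
We also define a probability density on $\mathbb R/\mathbb Z$, with maximum $\varphi(0)=s$, by
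\[
\varphi(x)=\frac{\theta}{\tan\theta\,\cos^2(\theta(1-2x))},\qquad 0\le x\le1 .
\]
Informally, $e^{-I}$ is the probability that a block mass is $s$ times its mean, and $e^{-p}$ is the probability that a squared entry is $p$ times its block average. For $D>-1$ let $\theta_D$ solve
\[
p+I=g\theta(2\tan\theta-\theta)=(2+D)\log N,
\]
and put $Y_D=Y(\theta_D)$.

\begin{theorem}[Exact delocalization]\label{T1}
Assume \eqref{cond} and let $\mathcal M=N\max_{\lambda_k\in J}\|\psi_k\|_\infty^2$. Then $\mathcal M/Y_0\to1$ in probability. Moreover, for every fixed $D>0$,
\[
\P(\mathcal M\ge Y_D)=N^{-D+o(1)}.
\]
\end{theorem}

The two limiting cases are
\[
\frac{Y_D}{N}\sim\frac{(2+D)\log N}{N}\quad(W^2\gg N\log N),\qquad
\frac{Y_D}{N}\sim\frac{3(2+D)^2\log^2N}{16(4-E_*^2)W^2}\quad(W^2\ll N\log N).
\]

\begin{theorem}[Limit shape]\label{T2}
Assume \eqref{cond} and let $\theta=\theta_0$. Suppose that $\mathcal M$ is attained by $\psi_k$ at a site in $\mathcal I_a$. For every fixed $M$,
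\[
\max_{|b|\le MW/\log N}\Big|\frac{Lq_{a+b}(k)}{\varphi(b/L)}-1\Big|\to0\quad\text{in probability}.
\]
\end{theorem}

If $W^2\ge cN\log N$, this describes the whole ring. If $W^2\ll N\log N$, it says that
\[
q_{a+b}(k)=\frac{1+o(1)}{2\ell(1+|b|/\ell)^2}\quad\text{for }|b|=O(\ell),\qquad \ell=\frac{2(4-E_*^2)W}{3\log N}=o(L).
\]
This profile has total mass $1+o(1)$, so $\psi_k$ has all but $o(1)$ of its mass on $o(N)$ sites.

\begin{theorem}[Block masses and simultaneous quantum unique ergodicity]\label{T3}
Assume \eqref{cond}. For $x>0$ let $s_x$ be the value of $s$ at which $I=x\log N$. The following hold in probability.
\begin{enumerate}
\item[(i)] $\max_{\lambda_k\in J}\max_aLq_a(k)=(1+o(1))s_1$.
\item[(ii)] $\max_{\lambda_k\in J}\max_a|Lq_a(k)-1|\to0$ if and only if $W^2/(N\log N)\to\infty$.
\item[(iii)] If $W^2=O(N\log N)$ and $0<x<1$, then $\#\{k:\lambda_k\in J,\ \max_aLq_a(k)\ge s_x\}=N^{1-x+o(1)}$.
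\end{enumerate}
\end{theorem}

\subsection{Estimates on block masses}

A sequence $\theta=\theta(N)$ is \emph{admissible} if $p(\theta)\asymp\log N$. Each $\theta_D$ is admissible. The theorems follow from three lemmas.

\begin{lemma}[Moments and continuity]\label{Lmom}
Let $\theta$ be admissible and $M$ fixed. For $|b|\le MW/\log N$ and $|\nu|\le1$,
\begin{equation}\label{mom}
\E\sum_{\lambda_k\in J}\Big(\frac{Lq_0(k)}{s}\Big)^{p}\Big(\frac{q_b(k)\,\varphi(0)}{q_0(k)\,\varphi(b/L)}\Big)^{\nu p}\le N^{1+C\nu^2+o(1)}e^{-I}.
\end{equation}
For each $D$ there is $C_D$ such that, with probability at least $1-N^{-D}$,
\begin{equation}\label{cont}
\Big|\log\frac{q_a(k)}{q_b(k)}\Big|\le C_D\Big(\frac{|a-b|\log N}{W}\Big)^{1/2}\quad\text{for all }a,b\text{ and all }\lambda_k\in J.
\end{equation}
\end{lemma}

\begin{lemma}[Existence of anomalous eigenvectors]\label{Lplant}
Let $\theta$ be admissible and $\eps>0$. Let $\cN$ be the number of $k$ with $\lambda_k\in J$ and $Lq_0(k)\ge(1-\eps)s$. Uniformly in $n\ge0$,
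\[
\P(\cN\le n)\le N^{-1+\eps}e^{I}(n+1)\,\P(\cN\ge1)+o(1).
\]
\end{lemma}

\begin{lemma}[Overlaps]\label{Lover}
Let $\sG(E)=|H-E-i/N|^{-1}$. Uniformly in $a$ and in $E,E'$ in the bulk,
\begin{equation}\label{over}
\tr P_a\sG(E)\prec W,\qquad \tr\sG(E)P_a\sG(E')P_a\prec\frac{W^2}{(1+N|E-E'|)^{1/2}}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\theta=\theta_D$. By \eqref{diff}, $d\log Y_D/dD$ lies between $1/(2+D)$ and $2/(2+D)$. A small change of $D$ is therefore equivalent to a small relative change of $Y_D$.

\emph{Upper bound.} For $x\in\mathcal I_a$ write $N|\psi_k(x)|^2=Lq_a(k)X$. By gauge invariance, $X/W$ has the law $\mathrm{Beta}(1,W-1)$ and is independent of the eigenvalues and block masses. Thus $\E X^n\le\Gamma(n+1)$ for real $n\ge1$. By \eqref{mom} with $\nu=0$,
\begin{equation}\label{first}
\E\sum_{\lambda_k\in J}\sum_x\Big(\frac{N|\psi_k(x)|^2}{Y}\Big)^p\le N^{2+o(1)}\,\Gamma(p+1)p^{-p}e^{-I}=N^{-D+o(1)}.
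\end{equation}
Markov's inequality gives the upper bounds in both assertions.

\emph{Lower bound.} Fix a small $\eps>0$, and put $n_0=N^{1-2\eps}e^{-I}$ and $n=\lceil n_0\rceil$. Lemma \ref{Lplant} gives
\begin{equation}\label{two}
\P(\cN\ge n)=1-o(1)\ \text{ if }n_0\ge1,\qquad \P(\cN\ge n)\ge n_0/4\ \text{ if }n_0<1 .
\end{equation}
Suppose that $\cN\ge n$ and that \eqref{cont} and \eqref{over} hold. By the first bound in \eqref{over}, a bulk interval of length $1/N$ contains $O_\prec(1)$ eigenvalues. We can therefore select $n'=\lceil nN^{-2\eps}\rceil$ of the eigenvectors counted by $\cN$ whose eigenvalues are $N^{-1+\eps}$-separated. By \eqref{cont} they satisfy $Lq_a\ge(1-2\eps)s$ for $0\le a<LN^{-\eps}$. For each such $a$, the unit vectors $e_k=P_a\psi_k/\sqrt{q_a(k)}$ have inner products $o(1)$, by the second bound in \eqref{over}.

Conjugate $H$ by independent Haar unitary matrices on the blocks; this preserves its law. In block $a$, reveal the first $\lceil W^{1-\eps}\rceil$ rows $\xi_j$ one at a time. Call row $j$ a success if $W|\ip{\xi_j}{e_k}|^2\ge p$ for some selected $k$. Before the first success, projecting away from the revealed rows changes each inner product $\ip{e_k}{e_l}$ by $O(pW^{-\eps})$. The next row is uniform on the unit sphere of a space of dimension $W'=(1-o(1))W$.

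The squared norm of its projection onto a line exceeds $x$ with probability $(1-x)^{W'-1}$. For a plane this probability is at most $(1+W'x)(1-x)^{W'-2}$. Hence the row succeeds for a given $k$ with probability $e^{-p}N^{o(1)}$, and for two given indices with probability at most $e^{-2p}N^{o(1)}$. Since $n'e^{-p}\le N^{-c}$, Bonferroni's inequality shows that it is a success with probability at least $n'e^{-p}N^{-o(1)}$.

We have at least $N^{1-2\eps}$ rows in all. So, conditionally on the original matrix, $\mathcal M\ge(1-2\eps)Y_D$ holds with probability at least $1-\exp(-N^{1-5\eps}ne^{-p})$. If $D>0$, then \eqref{two} gives
\[
\P(\mathcal M\ge(1-2\eps)Y_D)\ge cN^{-D-7\eps}.
\]
If $D<0$ and $\eps<|D|/8$, then $n_0\ge1$, because $I\le(1+D/2)\log N$. In this case the probability tends to one. Since $D$ and $\eps$ are arbitrary, both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
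Take $D=0$ and a deterministic $b$. Insert into \eqref{first} the power $\nu p$ of either ratio
\[
\frac Xp,\qquad \frac{q_{a+b}(k)\varphi(0)}{q_a(k)\varphi(b/L)}.
\]
For small $\nu$ the result is at most $N^{C\nu^2+o(1)}$, by Stirling's formula and \eqref{mom}. Choose $\nu=\pm c\eps$. Then the pairs $(k,x)$ for which either ratio differs from $1$ by more than $\eps$ contribute at most $N^{-c'\eps^2}$ to \eqref{first}. By Theorem \ref{T1}, the term of the maximizing pair exceeds $N^{-c'\eps^2/2}$ with probability tending to one. Thus both ratios tend to $1$ for this pair. In particular $Lq_a(k)=\mathcal M/X=(1+o(1))s$.

By \eqref{cont} and $|(\log\varphi)'|\le4p/g\le CL\log N/W$, a bounded number of values of $b$ suffices to control all $|b|\le MW/\log N$ to any fixed accuracy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By passing to subsequences, we may assume that $g/\log N$ tends to infinity or is bounded. In the first case $s_1\to1$, and (i) and (ii) follow from \eqref{cont}.

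In the second case the solution of $I=x\log N$ is bounded below, hence admissible, and $s_1\ge1+c$. By \eqref{diff}, $d\log s_x\asymp dx$. By \eqref{cont}, an eigenvector with $\max_aLq_a\ge s_x$ has $Lq_a\ge(1-o(1))s_x$ at one of at most $N^\eps$ deterministic blocks. Thus \eqref{mom} shows that there are at most $N^{1-x+2\eps}$ such eigenvectors, with probability tending to one. In particular there are none if $x>1$. For $x<x'<1$, apply Lemma \ref{Lplant} with $I=x'\log N$ and $\eps$ small. It shows that there are at least $N^{1-x'-2\eps}$ of them. This proves all three statements.
\end{proof}

\subsection{Strategy of the proofs of the main lemmas}

Section \ref{S3} gives an exact formula for the law of the block masses of an eigenvector. Section \ref{S4} compares this law with a Gaussian bridge, which yields Lemma \ref{Lmom}. The same computation, with a source term added, bounds a determinant $\cZ$ for typical eigenvalues. In Section \ref{S5} this determinant is the normalizing constant of the planting, and we obtain Lemma \ref{Lplant}. Section \ref{S6} proves Lemma \ref{Lover} and does not depend on the other sections.

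\section{Definition and properties of the eigenvector density}\label{S3}

\subsection{Gaussian comparison}

For an eigenpair $(E,\psi)$ with block masses $q_a$, put
\[
r_a=\sqrt{q_a},\quad t_a=\log q_a,\quad \tau_a=\tfrac12(t_{a+1}-t_a),\quad v_a=\frac{(Sq)_a}{q_a},\quad\gamma_a=\frac1{r_ar_{a+1}},\quad e_a=\frac{P_a\psi}{r_a}.
\]
The $L\times L$ matrix $h_{ab}=\ip{e_a}{He_b}$ satisfies $hr=Er$. Equivalently, there are real numbers $x_a$ and $y$ with
\begin{equation}\label{h}
h_{a,a+1}=x_a+iy\gamma_a/\|\gamma\|,\qquad h_{aa}=E-x_ae^{\tau_a}-x_{a-1}e^{-\tau_{a-1}}.
\end{equation}
Call the eigenpair \emph{regular} if $\osc t:=\max t-\min t\le1$ and $Ly^2\le1$. Let $V=P_0HP_0$ and $\mathsf n^2=\|Ve_0\|^2-h_{00}^2$. We set
\[
\omega=\sqrt{1-E^2/4},\qquad \mu=E/2+i\omega,\qquad \fD=|\det(1-\mu^2S)|,
\]
and write $\omega_*$ for the value of $\omega$ at $E_*$. Let $G_\perp$ be the inverse of $H-E$ on $\psi^\perp$, and let $P_0'=P_0-e_0e_0^*$. For admissible $\theta$ define
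\begin{equation}\label{Z}
\cZ=\det(1+\Lambda P_0'G_\perp^2P_0'),\qquad \Lambda=\frac{p^2s}{WN\omega_*^2}.
\end{equation}

Define $\rho_E$ by $\E\sum_kF(H,\lambda_k,\psi_k)=\int\rho_E[F]\,dE$. Let $\mathbf P$ be the centered Gaussian measure under which $y$ and $t$ (modulo constants) are independent, $y$ has variance $1/(6W)$, and $t$ has covariance $\cC_E/W$. Here, on $\one^\perp$,
\begin{equation}\label{C}
\cC_E=\frac{1+S}{(1-S)\,((1+S)^2-E^2S)}\le\frac{2}{4-E_*^2}\,\frac1{1-S}+C\qquad(E\in J).
\end{equation}
Note that $-\frac13\le S\le1$ and $(1+S)^2-E^2S=|1-\mu^2S|^2\ge c$. By \eqref{C}, the covariance of $t$ is dominated by that of a random walk bridge with steps of variance $C/W$. Hence $\osc t$ is sub-Gaussian on the scale $\sqrt{L/W}$, and $\mathbf P(\text{regular})\to1$.

\begin{proposition}\label{P}
The following hold uniformly in $E\in J$.
\begin{enumerate}
\item[(i)] Fix $M,\eps>0$. If $0\le F(\tau,y)\le N^M\exp(M\sqrt{W\log N}\,\|\tau\|)$, then for large $N$
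\[
\rho_E[F]\le C_\eps N\|F\|_{L^{1+\eps}(\mathbf P)}+e^{-c\sqrt N}.
\]
\item[(ii)] If $\theta$ is admissible and $|E-E_*|\le1/\log N$, then $\rho_E[\one(\mathrm{regular})\cZ]\le N^{1+o(1)}e^{2p+I}$.
\item[(iii)] Outside a set of $\rho_E$-measure $e^{-c\sqrt N}$, we have $h_{00}=E/3+o(1)$ and $\mathsf n^2=2/9+o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Lemma \ref{Lmom}]
For $0\le x\le1$ let
\[
j(x)=\frac12-\int_0^x\varphi=\frac{\tan(\theta(1-2x))}{2\tan\theta}.
\]
Direct computation, with one integration by parts for the last identity, gives
\begin{equation}\label{j}
(\log\varphi)'=-\frac{8p}{g}j,\qquad \int_0^1j^2=\frac{gI}{4p^2},\qquad\int_0^1\varphi\log\varphi=\log s-\frac{2I}p .
\end{equation}
Let $\varphi_a$ be the integral of $\varphi$ over the arc of length $1/L$ centered at $a/L$, and let $j_a=j((a+\frac12)/L)$. Jensen's inequality gives $\sum\varphi_a(t_a-\log\varphi_a)\le0$ and $\sum\varphi_a\log(L\varphi_a)\le\int\varphi\log\varphi$. Hence
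\[
p\log\frac{Lq_0}{s}\le p\Big(t_0-\sum_a\varphi_at_a\Big)-2I=p\sum_{a=0}^{L-1}j_a(t_a-t_{a+1})-2I .
\]
Let $f(t)=p\sum j_a(t_a-t_{a+1})+\nu p(t_b-t_0)$. The operator $3(1-S)$ is the Laplacian of the ring, $\sum j_a=0$, and $j$ is monotone and bounded. So \eqref{C} and \eqref{j} give, with $b$ represented in $[0,L)$,
\begin{align*}
\tfrac12\mathrm{Var}_{\mathbf P}f&\le\frac{4p^2}{g}\int_0^1j^2-\frac{8\nu p^2}{g}\int_0^{b/L}j+\frac{C\nu^2p^2|b|}{W}+\frac{Cp^2}W\\
&\le I+\nu p\log\frac{\varphi(b/L)}{\varphi(0)}+C\nu^2\log N+o(1).
\end{align*}
Also $|f|\le C\sqrt{W\log N}\|\tau\|$. Proposition \ref{P}(i) with $F=e^f$ and $\eps$ arbitrarily small gives \eqref{mom}.

For \eqref{cont}, take $F=\exp\big((W\log N/|a-b|)^{1/2}(t_a-t_b)\big)$. Then $\rho_E[F]\le N^C$. Markov's inequality and a union bound complete the proof.
\end{proof}

\subsection{An exact formula}

Let $\alpha,\beta\ge0$ and $u\in\mathbb R^L$, and put $O_a=\diag(e^{u_a/2},e^{-u_a/2})$. Let $\mathsf e_{12},\mathsf e_{21}$ be the off-diagonal $2\times2$ matrix units. For $U_a\in U(2)$ define
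\begin{align*}
\cA&=\sum_a\log v_a+\tfrac32\tr h^2-\tfrac12LE^2,\\
\cB&=\sum_a(\log\det U_a-E\tr U_a)+\tfrac12\sum_{a,b}S_{ab}\tr U_aU_b+L(1+\tfrac12E^2),\\
\Sigma&=W\beta e^{-u_0}U_0^{21}-W\alpha\sum_ae^{u_a}U_a^{12}\\
&\qquad-\frac W3\sum_a\Big[(e^{u_a-u_{a+1}}-1)U_a^{12}U_{a+1}^{21}+(e^{u_{a+1}-u_a}-1)U_a^{21}U_{a+1}^{12}\Big],\\
\cT&=(E-h)\otimes1-\sum_aC_a\otimes O_aU_aO_a^{-1}-\alpha\,1\otimes\mathsf e_{21},
\end{align*}
where $(C_a)_{bb'}=S_{ab}\delta_{bb'}-S_{ab}r_bS_{ab'}r_{b'}/(Sq)_a$. We write $\det_{r^\perp}\cT$ for the determinant of the compression of $\cT$ to $r^\perp\otimes\C^2$.

\begin{lemma}\label{Lexact}
For $F=F(\tau,x,y)\ge0$,
\begin{multline}\label{exact}
\rho_E\big[F\det(1+\alpha\beta P_0'G_\perp^2P_0')\big]\\
=\mathsf K\int F\,\frac{\prod_av_a\det U_a}{\|\gamma\|}\,e^{-W\cA-W\cB+\Sigma}\,{\det}_{r^\perp}\cT\;dt\,dx\,dy\,dU .
\end{multline}
Here $dt=\prod_{a\ne0}d(t_a-t_0)$, $dU$ is the Haar probability measure on $U(2)^L$, and $\mathsf K\asymp(3^{3/2}W^3)^L$.
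\end{lemma}

\begin{proof}
The vector $(H-E)\psi$ lies in the real hyperplane $\im\ip\psi\cdot=0$. As a function of $(E,[\psi])\in\mathbb R\times\C\mathrm P^{N-1}$, it has Jacobian $\det_{\psi^\perp}(H-E)^2$ at a zero. The Kac--Rice formula gives
\begin{equation}\label{KR}
\rho_E[F]=\int\mathsf p_\psi(E\psi)\,\E\big[F\,{\det}_{\psi^\perp}(H-E)^2\,\big|\,H\psi=E\psi\big]\,d\psi .
\end{equation}
Here $\mathsf p_\psi$ is the density of $H\psi$, and $d\psi$ is the Fubini--Study volume, of total mass $\pi^{N-1}/(N-1)!$. Its image on the block masses is $\pi^{N-1}(W-1)!^{-L}\prod q_a^W\,dt$.

By gauge invariance we may take $e_a$ to be the first coordinate vector of $\mathcal I_a$. Call the other coordinates generic. The entries between generic coordinates are not affected by the conditioning. For a generic $i\in\mathcal I_a$, the condition $\sum_bH_{i,e_b}r_b=0$ contributes the density $W/(\pi(Sq)_a)$. It leaves the row $(H_{i,e_b})_b$ Gaussian with covariance $C_a/W$, independently for different $i$.

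The condition $hr=Er$ is solved by \eqref{h}. Its real part has Jacobian $\prod r_a$ with respect to $(h_{aa})$. Its imaginary part is the map $\diag(1/r)\nabla\diag(1/\gamma)$ applied to $(\im h_{a,a+1})$, where $\nabla$ is a cyclic difference. The product of the nonzero singular values of this map is the norm of its adjugate, namely $\|\gamma\|\prod r_a$. Thus the law of $(t,x,y)$, before the determinant is included, is
\begin{equation}\label{bos}
\pi^{L-1}\Big(\frac{W^W}{W!}\Big)^L\Big(\frac{3W}{\pi}\Big)^{3L/2}2^{-L/2}e^{-WLE^2/2}\;\frac{\prod v_a}{\|\gamma\|}\,e^{-W\cA}\,dt\,dx\,dy .
\end{equation}

It remains to average $\det_{\psi^\perp}((H-E)^2+\alpha\beta P_0')$. This is the determinant of
\[
(E-H)\otimes1+\beta P_0'\otimes\mathsf e_{12}-\alpha\,1\otimes\mathsf e_{21}\quad\text{on }\psi^\perp\otimes\C^2 .
\]
Write it as a Grassmann integral, with two-component variables $\chi_i$ for the generic coordinates and variables $\vartheta$ for $r^\perp\otimes\C^2$. Let $X_a=\sum_i\chi_i\bar\chi_i$, summed over the generic $i\in\mathcal I_a$. Let $z_a=E+\beta\delta_{a0}\mathsf e_{12}-\alpha\mathsf e_{21}$. After the Gaussian average the integrand is the exponential of
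\[
\sum_a\tr z_aX_a-\frac1{2W}\sum_{a,b}S_{ab}\tr X_aX_b-\bar\vartheta\Big[(E-h)\otimes1-\alpha\,1\otimes\mathsf e_{21}-\frac1W\sum_aC_a\otimes X_a\Big]\vartheta .
\]
For every entire function $f$ of a $2\times2$ matrix,
\[
\int f(X_a)\,d\chi=\frac{(W-1)!\,W!}{W^{2W-2}}\int_{U(2)}f(WO_aUO_a^{-1})\det U^{1-W}dU .
\]
Indeed, for $f(X)=e^{\tr AX}$ both sides equal $\det A^{W-1}$, by the character expansion, and derivatives in $A$ give all polynomials. Apply this identity in each block and integrate over $\vartheta$. Together with \eqref{bos} this gives \eqref{exact}. The size of $\mathsf K$ follows from Stirling's formula and $L\le W$.
\end{proof}

\subsection{Coercivity of the action}

Let $\zeta=(\tau,x-E/3,y)$, where $\sum\tau_a=0$. Then $\cA=0$ at $\zeta=0$. Let $\cA_2$ be the quadratic part of $\cA$ at this point.

\begin{lemma}\label{LA}
We have
\begin{equation}\label{coer}
\cA\ge c\sum_a\min(\tau_a^2,|\tau_a|)+c\|x-E/3\|^2+cy^2 .
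\end{equation}
The measure $e^{-W\cA_2}dt\,dx\,dy$ has total mass $\asymp(2\pi/(\sqrt3W))^LL^{-1/2}\fD^{-1}$. Its normalized $(t,y)$-marginal is $\mathbf P$.
\end{lemma}

\begin{proof}
We identify $r$ and $v$ with diagonal matrices when convenient. Without conditioning, $\re(hr)$ is Gaussian with covariance $r(v+S)r/(2W)$. Therefore
\begin{equation}\label{minx}
\min_x\cA=\sum_a\log v_a+E^2\big(\ip\one{(v+S)^{-1}\one}-L/2\big)+3y^2 .
\end{equation}
The matrix $v-S$ has the positive null vector $q$, so $v\ge S$. We claim that every diagonal $v\ge S$ satisfies
\begin{equation}\label{var}
\sum_a\log v_a+4\ip\one{(v+S)^{-1}\one}\ge2L .
\end{equation}
For such $v$ we have $v+S\ge\frac23$, because $\ip f{(v+S)f}\ge\ip{|f|}{(v-S)|f|}+\frac23\|f\|^2$.

For $\eta>0$, add $\eta^2\ip\one{(v-S)^{-1}\one}$ to the left side of \eqref{var}. On the open set $\{v>S\}$ the sum diverges at infinity, and it diverges at the boundary by the Perron--Frobenius theorem. So it has a minimizer. At the minimizer $1/v_a=|\mathfrak m_a|^2$, where
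\[
\mathfrak m=-2(v+S)^{-1}\one+i\eta(v-S)^{-1}\one,\qquad\im\mathfrak m>0 .
\]
Hence $2+i\eta+S\mathfrak m=-v\bar{\mathfrak m}=-1/\mathfrak m$. This vector Dyson equation has a unique solution with positive imaginary part \cite{HRS}. So $\mathfrak m$ is constant and equals the Stieltjes transform of the semicircle law at $2+i\eta$. The minimum therefore tends to $2L$ as $\eta\to0$. This proves \eqref{var} for $v>S$, and for $v\ge S$ by continuity.

By \eqref{minx} and \eqref{var}, $\cA\ge\omega^2\sum\log v_a+3y^2$. The function $\log v_a-\frac23(\tau_a-\tau_{a-1})$ of $(\tau_{a-1},\tau_a)$ is convex, with a nondegenerate minimum $0$ at the origin. Hence $\sum\log v_a\ge c\sum\min(\tau_a^2,|\tau_a|)$.

Next use $\frac32h_{aa}^2\ge\nu_ah_{aa}-\nu_a^2/6$ with $\nu_a=E\,\one(|\tau_{a-1}|,|\tau_a|\le1)$. In the resulting lower bound for $\cA$, the coefficient of $-x_a$ is $\nu_ae^{\tau_a}+\nu_{a+1}e^{-\tau_a}$. These coefficients are bounded, and they differ from $2E$ by at most $C\sum\min(\tau_a^2,1)$ in $\ell^1$. Completing the square gives $\cA\ge\|x-E/3\|^2-C\sum\min(\tau_a^2,1)$. A convex combination of the two lower bounds gives \eqref{coer}.

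To second order in $t$,
\[
\sum\log v_a=\tfrac12\ip t{(1-S^2)t},\qquad\ip\one{(v+S)^{-1}\one}=\frac L2-\frac12\Big\langle t,\frac{S(1-S)}{1+S}t\Big\rangle .
\]
So the Hessian of \eqref{minx} in $t$ is $\cC_E^{-1}$. The Hessian of $\cA$ in $x$ is $9(1+S)$. The mass follows, since $\det_{\one^\perp}(1-S)=3^{1-L}L^2$ and $dt$ is $\sqrt L$ times the Euclidean measure on $\one^\perp$.
\end{proof}

\section{Analysis of the integral}\label{S4}

In this section we prove Proposition \ref{P}. We treat (i) and (ii) together. In case (i) take $\alpha=\beta=0$ and $u=0$. In case (ii) take
\[
F=\one(\text{regular}),\qquad\alpha=\frac p{N\omega_*},\qquad\beta=\frac{ps}{W\omega_*},\qquad u_a=\log\varphi(a/L),
\]
so that $\alpha\beta=\Lambda$. Write $u'_a=u_{a+1}-u_a$. By \eqref{j} and the formula for $\varphi$,
\begin{equation}\label{u}
\begin{gathered}
|u'_a|\le\frac{C\log N}W,\qquad\max|u_a|+\sum|u'_a|\le C\log\log N,\qquad\frac{W\omega_*^2}3\sum(u'_a)^2\le I,\\
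\sum e^{u_a}=(1+o(1))L,\qquad e^{-u_a}\le C(1+p/g)=o(\log N).
\end{gathered}
\end{equation}
Put $\delta=(L/W)^{1/4}$. Then $\delta\to0$ and $W\delta^2=\sqrt N\gg L$.

\medskip\noindent\textbf{Step 1} (Large fields).
Write $U_a=X_a+iZ_a$ with $X_a,Z_a$ Hermitian. Since $\tr(X_a^2+Z_a^2)=2$,
\begin{align}
\re\cB&=\tfrac12\sum_{a,b}(1+S)_{ab}\tr(X_a-\tfrac E2)(X_b-\tfrac E2)+\tfrac12\sum_{a,b}(1-S)_{ab}\tr Z_aZ_b\notag\\
&\ge c\sum_a\big(\|X_a-\tfrac E2\|^2+\|U_{a+1}-U_a\|^2\big).\label{reB}
\end{align}
By \eqref{u}, $|\Sigma|\le C\log N+CW\sum|u_a'|\,\|U_{a+1}-U_a\|\le C\log N+\frac W4\re\cB$. By \eqref{coer}, $F\le N^Ce^{W\cA/4}$.

The determinant of a compression of codimension two is bounded by the norm of the exterior power $\wedge^{2L-2}$. Conjugation by $O=\bigoplus O_a$ changes this norm by at most $e^{2\max|u_a|}\le(\log N)^C$. The matrix $O^{-1}\cT O$ is banded, with squared Hilbert--Schmidt norm at most $CL+C\tr h^2$. Hence $|\det_{r^\perp}\cT|\le Ne^{CL+C\cA}$. Also $\prod v_a\le e^{C\cA}$ and $\|\gamma\|\ge1$. The integrand of \eqref{exact}, including $\mathsf K$, is thus at most
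\[
N^CC^LW^{3L}e^{-W(\cA+\re\cB)/2}.
\]
By \eqref{coer} and \eqref{reB}, the integral of $e^{-W(\cA+\re\cB)/4}$ is at most $C^LW^{-3L+2}$. So the region $\cA+\re\cB\ge c\delta^2$ contributes at most $e^{-c'\sqrt N}$.

We may therefore restrict to $\|\zeta\|\le\delta$ and to three disjoint regions for $U$:
\begin{align*}
\mathcal U_\pm&:\quad U_a=\mu^{\pm1}e^{i\xi_a},\quad\xi_a\text{ Hermitian},\quad\|\xi\|\le\delta;\\
\mathcal U_0&:\quad U_a=\mu e^{i\xi_a^+}\Pi_a+\bar\mu e^{i\xi_a^-}(1-\Pi_a),\quad\xi_a^\pm\in\mathbb R,\quad\|\xi\|\le\delta,\quad\sum d_a\le\delta^2 .
\end{align*}
Here $\Pi_a$ is a projection of rank one, $d_a=1-\tr\Pi_a\Pi_{a+1}$, and $\|\xi\|$ is the Euclidean norm of the whole family. Steps 2--6 concern $\mathcal U_0$. By Weyl's formula,
\[
dU_a=\pi^{-2}\sin^2\big(\arg\mu+\tfrac12(\xi_a^+-\xi_a^-)\big)\,d\xi_a^+d\xi_a^-d\Pi_a ,
\]
where $d\Pi_a$ is the uniform probability measure.

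\medskip\noindent\textbf{Step 2} (Rotation of the contour).
Let $n_a=\mu e^{i\xi_a^+}-\bar\mu e^{i\xi_a^-}$, which equals $2i\omega$ at $\xi=0$. Since $\mu^2-E\mu+1=0$,
\begin{equation}\label{Bexp}
\cB=\tfrac12\sum_\pm(\xi^\pm)^T(1-\mu^{\pm2}S)\xi^\pm+\cB_3(\xi)-\tfrac13\sum_an_an_{a+1}d_a .
\end{equation}
Here $\cB_3$ is a sum of analytic functions of neighboring variables, each vanishing to third order.

The real symmetric matrices $\Theta^\pm=\arg(1-\mu^{\pm2}S)$ have norm at most $\pi/2-c$. For fixed $\zeta$ and $\Pi$, deform the ball $\|\xi\|\le\delta$ through
\[
\xi^\pm=e^{-i\sigma\Theta^\pm/2}\tilde\xi^\pm,\qquad 0\le\sigma\le1,\qquad\tilde\xi\text{ real},\quad\|\tilde\xi\|\le\delta .
\]
The integrand is holomorphic in $\xi$. By Stokes' theorem, the integrals at $\sigma=0$ and $\sigma=1$ differ by an integral over $\|\tilde\xi\|=\delta$. There $\re\cB\ge c\delta^2+c\sum d_a$ and $|\Sigma|=o(W\delta^2)$, and the other bounds of Step 1 still apply. This boundary has volume at most $N^C(C\delta^2/L)^L=W^{-L}e^{o(W\delta^2)}$. Also $\int e^{-cW\sum d_a}d\Pi\le(C/W)^{L-1}$. So the boundary contributes at most $e^{-c\sqrt N}$.

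From now on $\sigma=1$. The quadratic part of \eqref{Bexp} is then the positive form $\frac12\sum_\pm(\tilde\xi^\pm)^T|1-\mu^2S|\tilde\xi^\pm$. We write $w=(\zeta,\xi)$.

\medskip\noindent\textbf{Step 3} (The determinant).
For $f\in\C^L$ put $(\nabla_rf)_a=\gamma_a^{-1/2}(f_{a+1}/r_{a+1}-f_a/r_a)$. This operator has kernel $\C r$ and range $(\gamma^{1/2})^\perp$. Its adjugate is $\pm r(\gamma^{1/2})^T$, so $\det_{r^\perp}\nabla_r^*\nabla_r=\sum\gamma_a$. We have
\[
\ip f{C_af}=\frac1{9(Sq)_a}\sum_{\{b,b'\}\subset\{a-1,a,a+1\}}q_bq_{b'}\Big|\frac{f_b}{r_b}-\frac{f_{b'}}{r_{b'}}\Big|^2 .
\]
Hence $C_a=\nabla_r^*D_a\nabla_r$, where $D_a$ is supported on $\{a-1,a\}$ and is analytic in $(\tau_{a-1},\tau_a)$. At $\tau=0$ we have $D_a=\frac19\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$ and $\sum D_a=\frac13(1+S)$. By \eqref{h} and summation by parts, as forms on $r^\perp\otimes\C^2$,
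\[
\cT=\nabla_r^*(\cD+\cR_1+\cR_2)\nabla_r,\qquad\cD=\diag(x)\otimes1-\sum_aD_a\otimes O_aU_aO_a^{-1},
\]
\[
(\cR_1)_{ab}=-\frac{iy\sqrt{\gamma_a\gamma_b}}{\|\gamma\|}\operatorname{sgn}(b-a),\qquad\cR_2=-\alpha(\nabla_r\nabla_r^*)^{-1}\otimes\mathsf e_{21}.
\]
Here $0\le a,b<L$, and the inverse is taken on the range. We denote $O^{-1}XO$ by $\hat X$.

Let $\cD_\Pi$ be the value of $\cD$ at $w=0$ and $u=0$. If $\Pi$ is constant, its two blocks are $\frac13\mu^{\mp1}(1-\mu^{\pm2}S)$. In general
\[
\cD_\Pi^*\cD_\Pi=\tfrac19|1-\mu^2S|^2\otimes1+\mathcal E,
\]
where $\mathcal E$ is banded and each entry is bounded by a sum of nearby terms $C\sqrt{d_a}$. The entries of its partial trace over $\C^2$ are bounded by sums of nearby terms $Cd_a$, because $\tr\Pi_a=1$ and $\tr\Pi_a\Pi_b=1-\frac12\|\Pi_a-\Pi_b\|_\HS^2$. By concavity of $\log\det$, $|\det\cD_\Pi|\le C9^{-L}\fD^2$. Moreover $\cD_\Pi^{-1}$ and $\hat\cD^{-1}$ are bounded. Expanding around $\cD_\Pi$ gives
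\begin{equation}\label{detD}
|\det\hat\cD|\le C9^{-L}\fD^2\exp\Big(l(w)+C\sum|u_a'|\Big),
\end{equation}
where $l$ is real linear, with bounded coefficients that depend on $\Pi$.

Since $\hat\cD$ is banded with bounded inverse, the entries of $\hat\cD^{-1}$ decay exponentially. Hence
\[
|\tr\hat\cD^{-1}\hat\cR_1|\le C|y|\sum\gamma_a/\|\gamma\|\le C\sqrt L|y| .
\]
In case (i), $\|\cR_1\|_\HS^2\le2Ly^2$ and $\cR_2=0$. In case (ii) the entries of $\cR_1$ are $O(1/L)$, so \eqref{u} gives
\[
\|\hat\cR_1\|_\HS^2\le CL^{-2}\sum_{a,b}e^{u_a-u_b}=o(\log N).
\]
If $f\perp r$, then $\|f\|\le\sum\gamma_b^{1/2}|(\nabla_rf)_b|$. So the diagonal entries of $(\nabla_r\nabla_r^*)^{-1}$ are at most $4\gamma_a\le CL$. By positivity, the trace norm satisfies
\[
\|\hat\cR_2\|_1\le C\alpha L\sum e^{u_a}\le CpL/W=o(\log N).
\]

For $n\times n$ matrices, the inequalities $x\le e^{x-1}$ and $2x\le1+x^2$, applied to singular values, give
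\[
\|\wedge^{n-2}(1+X_1+X_2)\|\le\exp\big(2+\re\tr X_1+\tfrac12\|X_1\|_\HS^2+\|X_2\|_1\big).
\]
Apply this to $X_i=\hat\cD^{-1}\hat\cR_i$, and use $\|\wedge^{2L-2}\hat\cD\|\le C|\det\hat\cD|$ and $(\sum\gamma_a)^2/\|\gamma\|\le L^{5/2}e^{\osc t}$. With \eqref{detD} we obtain, in case (i),
\begin{equation}\label{detT}
\frac{|\det_{r^\perp}\cT|}{\|\gamma\|}\le CL^{5/2}9^{-L}\fD^2\exp\big(l(w)+\osc t+CLy^2\big).
\end{equation}
In case (ii) the same bound holds with an additional factor $N^{o(1)}$.

\medskip\noindent\textbf{Step 4} (The source).
For $i\ne j$ we have $U_a^{ij}=n_a\Pi_a^{ij}$, so $|U_a^{ij}|\le(1+o(1))\omega$. By \eqref{u}, each of the first two terms of $\Sigma$ has modulus at most $(1+o(1))p$. The part of the last term that is even in $u'$ has modulus at most $(1+o(1))I$. The odd part is
\[
-\frac W3\sum_a\sinh(u_a')\,n_an_{a+1}\big(\Pi_a^{21}\Pi_{a+1}^{12}-\Pi_a^{12}\Pi_{a+1}^{21}\big).
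\]
The bracket is purely imaginary and $O(\sqrt{d_a})$, and $n_an_{a+1}$ is real at $\xi=0$. So the real part of this sum is $O(\delta^2\log N)$. Thus, in case (ii),
\begin{equation}\label{source}
\re\Sigma\le2p+I+o(\log N).
\end{equation}

\medskip\noindent\textbf{Step 5} (Gaussian integration).
Let $\mathbf E$ be the Gaussian expectation in $(\zeta,\tilde\xi)$ defined by the quadratic parts of $W\cA$ and $W\cB$. Its covariance is at most $C/W$. Let $\mathsf B$ be the product of the two balls of radius $\delta$.

Expand $\cA$, \eqref{Bexp}, $\prod v_a\det U_a$ and the Weyl density around $w=0$. On $\mathsf B$, the terms not yet accounted for, together with $l$, contribute a factor of modulus at most
\[
C\exp\Big(l_1(w)-W\re Q_3(w)+CW\|w\|_4^4+CW\sum d_a^2\Big).
\]
Here $l_1$ is real linear with $\|l_1\|^2\le CL+CW^2\sum d_a^2$, and $Q_3$ is a homogeneous cubic polynomial with bounded nearest-neighbor coefficients. We used $2d_a|\xi_b|^2\le d_a^2+|\xi_b|^4$. We claim that, for each fixed $n$ and large $N$,
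\begin{equation}\label{gauss}
\mathbf E\,\one_{\mathsf B}\,e^{nW\|w\|_4^4}\le C_n,\qquad\mathbf E\,\one_{\mathsf B}\,e^{-nW\re Q_3}\le C_n .
\end{equation}

Let $\mathsf m=\mathbf E\|w\|_4$, so that $W\mathsf m^4\le CL/W$. On $\mathsf B$ we have $\|w\|_4^4\le8\mathsf m^4+C\delta^2(\|w\|_4-\mathsf m)_+^2$. Since $\delta\to0$, Gaussian concentration gives the first bound. The Gaussian measure conditioned on the convex set $\mathsf B$ satisfies a logarithmic Sobolev inequality with constant $C/W$. By \cite{BG}, such a measure satisfies $\E e^{f-\E f}\le\E e^{C|\nabla f|^2/W}$. The function $f=-nW\re Q_3$ is odd, and $|\nabla f|^2\le Cn^2W^2\|w\|_4^4$. So the second bound follows from the first.

All fixed moments of $e^{\osc t+CLy^2}$ are bounded, and $\mathbf Ee^{nl_1}\le\exp(Cn^2\|l_1\|^2/W)$. By H\"older's inequality, the Gaussian expectation of $F$ times all these factors is at most
\[
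C_\eps\|F\|_{L^{1+\eps}(\mathbf P)}\exp\Big(C_\eps W\sum d_a^2\Big).
\]

\medskip\noindent\textbf{Step 6} (Angular integration).
Let $\kappa(d)=\one(d\le\delta^2)\exp(-\frac43W\omega^2d+C_\eps Wd^2)$. The projections form a two-sphere, on which $d$ is uniformly distributed in $[0,1]$. Expansion in spherical harmonics gives
\[
\int\prod_a\kappa(d_a)\,d\Pi=\sum_{j\ge0}(2j+1)\kappa_j^L,\qquad\kappa_j=\int_0^1\kappa(x)\mathsf P_j(1-2x)\,dx,
\]
where $\mathsf P_j$ is the Legendre polynomial. We have $\kappa_0=3(1+O(W^{-1}))/(4W\omega^2)$. Martin's inequality $|\mathsf P_j(x)|\le(1+j(j+1)(1-x^2))^{-1/4}$ \cite{Ma} gives $|\kappa_j|/\kappa_0\le1-c\min(1,j^2/W)$. Parseval's identity gives $\sum(2j+1)\kappa_j^2\le CW\kappa_0^2$. Splitting the sum at $j=\sqrt W$, we find that the angular integral is at most $C\kappa_0^LW/L$.

We now multiply $\mathsf K$, the mass in Lemma \ref{LA}, the constant in \eqref{detT}, the Weyl density, the Gaussian mass in $\tilde\xi$, and the angular integral:
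\[
(3^{3/2}W^3)^L\cdot\Big(\frac{2\pi}{\sqrt3W}\Big)^L\frac1{\sqrt L\,\fD}\cdot\frac{L^{5/2}\fD^2}{9^L}\cdot\Big(\frac{\omega^2}{\pi^2}\Big)^L\cdot\Big(\frac{2\pi}W\Big)^L\frac1\fD\cdot\Big(\frac3{4W\omega^2}\Big)^L\frac WL=N .
\]
With \eqref{source}, this proves the bounds (i) and (ii) for the contribution of $\mathcal U_0$.

\medskip\noindent\textbf{Step 7} (The scalar saddles, and part (iii)).
On $\mathcal U_\pm$, the action $\cB$ is an imaginary constant plus $\frac12\sum(1-\mu^{\pm2}S)_{ab}\tr\xi_a\xi_b$ plus local terms of order at least three. The Haar density is the analytic function $(2\pi)^{-3}(1+O(\|\xi_a\|^2))$. Steps 2--5 apply with $4L$ variables $\xi$, without $\Pi$, and with $|\Sigma|=o(\log N)$. The last three factors in the product above are replaced by $(2\pi)^{-3L}(2\pi/W)^{2L}\fD^{-2}$. This multiplies the product by $L/(W3^L\fD)$. Now $3^L\fD=|z^L+z^{-L}-2|$, where $z+z^{-1}=3\bar\mu^2-1$ and $|z|\ge1+c$. Hence $3^L\fD\ge c$, and (i) and (ii) follow.

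By Step 1, $\rho_E[\one(\|\zeta\|>\delta)]\le e^{-c\sqrt N}$. If $\|\zeta\|\le\delta$, then $h_{00}=E/3+O(\delta)$ and $(C_0)_{00}=2/9+O(\delta)$. Under the conditional Gaussian law in \eqref{KR}, $\mathsf n^2$ is a sum of $W-1$ independent exponential variables of mean $(C_0)_{00}/W$. It deviates from its mean by more than $\delta$ with probability at most $e^{-cW\delta^2}$. The squared determinant in \eqref{KR} has degree at most $12$ in the entries $H_{i,e_b}$, $i\in\mathcal I_0$, and their conjugates. By the Cauchy--Schwarz inequality and Gaussian hypercontractivity, this weight increases the probability to at most $Ce^{-cW\delta^2/2}$. This proves (iii). \qed

\section{Planting an anomalous eigenvector}\label{S5}

\subsection{The cost of planting}

Let $G(z)=(H-z)^{-1}$. For real $E$ outside the spectrum, consider the $W\times W$ matrices
\[
\Gamma=P_0G(E)P_0,\qquad Q=P_0G(E)^2P_0 .
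\]
Given $H$ and $E$, let $b\in\C^{\mathcal I_0}$ be a centered complex Gaussian vector with covariance $(1+\Lambda Q)^{-1}$. Put
\begin{equation}\label{plant}
w=\Gamma b,\qquad R=\|w\|,\qquad\hat w=\frac wR,\qquad\tilde H=H-\frac{bw^*+wb^*}{R^2}+\frac{\ip wb\,ww^*}{R^4}.
\end{equation}
Then $\tilde H$ differs from $H$ only in the block $V$, and $G(E)b$ is an eigenvector of $\tilde H$ with eigenvalue $E$.

\begin{lemma}\label{Lcost}
For every measurable $T\ge0$ and $0<R_1<R_2$,
\begin{equation}\label{cost}
\int\E\Big[\frac{\ip{\hat w}{\Gamma\hat w}^2}{\det(1+\Lambda Q)}\one(R_1\le R\le R_2)\,T(\tilde H,E)\Big]dE\le\E\sum_kq_0(k)\,\Xi_k\,T(H,\lambda_k),
\end{equation}
where, in terms of the quantities attached to the $k$-th eigenpair,
\[
\Xi_k=4\int_{R_1}^{R_2}\exp\Big(-\frac{\Lambda R^2}{q_0}-(W-1)\log\Big(1+\frac{3W}{R^2}\Big)+\frac{9W^2}{R^2}\Big(\mathsf n^2+\frac{h_{00}^2}4\Big)\Big)dR .
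\]
\end{lemma}

\begin{proof}
Condition on all entries outside $V$. The block $V$ has density $\mathsf p(V)\propto e^{-3W\tr V^2/2}$. The Schur complement $M(E)=\Gamma^{-1}$ is $V$ plus a fixed function of $E$. So $A=-M'(E)$ is fixed, and $Q=\Gamma A\Gamma$. A unit null vector $e$ of $M(E)$ extends to an eigenvector of $H$ with $q_0=1/\ip e{Ae}$. At such a point, $(E,[e])\mapsto M(E)e$ has Jacobian $\ip e{Ae}\det(M_\perp)^2$, where $M_\perp$ is the compression to $e^\perp$. By the Kac--Rice formula, integration against
\begin{equation}\label{KR1}
\mathsf p(V)\det(M_\perp)^2\,dM_\perp\,de\,dE
\end{equation}
computes the expectation of $\sum_kq_0(k)(\,\cdot\,)$. Here $de$ is the Fubini--Study volume.

On the left side of \eqref{cost}, the determinant cancels the normalization of $b$. Substitute $b=Mw$. Then $db=\det M^2\,dw$ and $dw=2\pi R^{2W-1}dR\,de$, with $e=\hat w$. Also $\ip e{\Gamma e}\det M=\det M_\perp$. Write $Me=\varkappa e+f$ with $f\perp e$, so that $dV=dM_\perp\,d\varkappa\,df$. The block $\tilde V$ of $\tilde H$ is obtained by setting $\varkappa$ and $f$ to zero. We obtain the integral of $T(\tilde H,E)$ against \eqref{KR1}, taken at $\tilde V$, with the weight
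\[
2\pi^{1-W}\int_{R_1}^{R_2}R^{2W-1}e^{-\Lambda R^2/q_0}\int e^{-R^2(\varkappa^2+\|f\|^2)}\frac{\mathsf p(\tilde V+\varkappa ee^*+fe^*+ef^*)}{\mathsf p(\tilde V)}\,d\varkappa\,df\,dR .
\]
The ratio of densities is $\exp(-3W\varkappa h_{00}-\frac32W\varkappa^2-6W\re\ip f{\tilde Ve}-3W\|f\|^2)$. So the inner integral is at most
\[
\frac{\sqrt\pi}{R}\Big(\frac{\pi}{R^2+3W}\Big)^{W-1}\exp\Big(\frac{9W^2}{R^2}\Big(\mathsf n^2+\frac{h_{00}^2}4\Big)\Big).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{Lplant}}

Since $\cN$ increases with $\eps$, it suffices to prove the lemma for small $\eps$, with $N^{C\eps}$ in place of $N^\eps$. Put
\[
K=N^{\eps_0},\qquad\eta=K^{-11}/N,\qquad R_1=W/K,\qquad R_2=K^3W,
\]
where $\eps_0>0$ is fixed and much smaller than $\eps^2$. The constant in $K^C$ below is absolute. By \eqref{Z}, $1\le\Lambda WN\le K$. Let $J_0=\{E\in J:|E-E_*|\le1/\log N\}$.

Call an eigenvalue \emph{isolated} if it is simple and no other eigenvalue lies at distance less than $\eta$. Let $\cN'\le\cN$ be the number of isolated eigenvalues in $J$ with $Lq_0\ge(1-\eps/2)s$.

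\medskip\noindent\textbf{Step 1} (Typical matrices).
Call $k$ \emph{good} if $\lambda_k$ lies in the middle half of $J_0$, the eigenpair is regular, $\cZ\le Ke^{2p+I}$, and no other eigenvalue lies within $1/(KN)$ of $\lambda_k$.

By the local law \eqref{in1} below, the middle half of $J_0$ contains at least $cN/\log N$ eigenvalues with probability tending to one. By Proposition \ref{P}(i), the expected number of irregular ones is $o(N/\log N)$. By Proposition \ref{P}(ii), the expected number of regular ones that violate the bound on $\cZ$ is at most $N^{1+o(1)}/K$. Finally, the Minami estimate of \cite[Theorem 3]{PSSS} says that the number $\nu$ of eigenvalues in an interval of length $x$ satisfies $\E\nu(\nu-1)\le(CNx)^2$. So the expected number that violate the gap condition is $O(N/K)$.

Let $\Omega$ be the event that at least $N/K$ indices are good, $\|V\|\le3$, and \eqref{over} holds with the factor $K$ in a neighborhood of $J$. Then $\P(\Omega)\to1$. In Steps 2 and 3 we fix $H\in\Omega$, a good $k$, and $E\in[\lambda_k+\eta,\lambda_k+2\eta]$. Probabilities in those steps refer to $b$.

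\medskip\noindent\textbf{Step 2} (The planted eigenvalue).
Let $G_k$ be the resolvent with its $k$-th spectral term removed, and let $e=P_0\psi_k/\sqrt{q_0(k)}$. Regularity gives $q_0(k)\asymp1/L$. For $|E'-\lambda_k|\le3\eta$, the gap condition and \eqref{over} give
\begin{equation}\label{Gk}
\tr P_0|G_k(E')|\le CK^2W,\qquad\tr P_0G_k(E')^2\le CK^3WN .
\end{equation}
Also $G_k(E)^2\le(1+o(1))G_k(\lambda_k)^2$. By Fischer's inequality for the splitting $\C e\oplus e^\perp$,
\begin{equation}\label{detQ}
\det(1+\Lambda Q)\le(1+\Lambda\ip e{Qe})\,\cZ^{1+o(1)}\le K^Ce^{2p+I}.
\end{equation}

The covariance of $b$ is at most $1$, and that of $G(E)b$ is at most $1/\Lambda$. Write $w=\ip{\psi_k}{Gb}P_0\psi_k+P_0G_kb$. Then \eqref{Gk} gives $\E R^2\le CK^4W^2$. On the other hand, by the Cauchy--Schwarz inequality and \eqref{Gk},
\[
\E|\ip ew|^2=\ip{\Gamma e}{(1+\Lambda Q)^{-1}\Gamma e}\ge\frac{\ip e{\Gamma e}^2}{1+\Lambda\ip e{Qe}}\ge\frac c{\Lambda L}\ge\frac{cW^2}K .
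\]
Thus, with probability $1-o(1)$, we have $R_1\le|\ip ew|\le R\le R_2$. In particular $|\ip e{\hat w}|\ge K^{-4}$. For $\lambda_k<E'\le\lambda_k+3\eta$ it follows that
\begin{equation}\label{pole}
|\ip{\hat w}{G(E')\hat w}|\ge\frac{cK^{-8}}{L\eta}-CK^2W\ge W .
\end{equation}
So the compression of $H$ to $\hat w^\perp$ has no eigenvalue in this interval. It is also the compression of $\tilde H$. By interlacing, $E$ is an isolated eigenvalue of $\tilde H$. With probability $1-o(1)$ we also have $\|b\|^2\le KW$, and then $\|\tilde V\|\le4$.

\medskip\noindent\textbf{Step 3} (The other eigenvectors).
We show that, with probability $1-o(1)$,
\begin{equation}\label{stable}
\cN'(\tilde H)\le\cN(H)+N^{2\eps}.
\end{equation}
We have $|G(E)|\le K^C\sG(E)$. For $|E'-E|\ge\frac12N^{-1+\eps}$, the bounds \eqref{over} give
\[
\E\ip w{\sG(E')w}\le\|P_0|G(E)|P_0\|\,\tr\sG(E')P_0|G(E)|P_0\le K^CW^3N^{-\eps/2}.
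\]
A nonnegative Gaussian quadratic form exceeds $K$ times its mean with probability at most $e^{-cK}$. Hence, with probability $1-o(1)$, for all such $E'\in N^{-1}\mathbb Z$ near $J$,
\begin{equation}\label{forms}
\ip w{\sG(E')w}\le K^CW^3N^{-\eps/2},\qquad\ip b{\sG(E')b}+|\ip wb|\le K^CW .
\end{equation}

Let $\tilde\lambda$ be counted by $\cN'(\tilde H)$, with $|\tilde\lambda-E|\ge N^{-1+\eps}$. At most $CK$ eigenvalues of $H$ lie within $1/N$ of $\tilde\lambda$. So some circle around $\tilde\lambda$, with radius in $[\eta/8,\eta/4]$, stays at distance $c\eta/K$ from the spectrum of $H$. On this circle $|G(z)|\le K^C\sG(E')$, where $E'$ is the nearest grid point. By \eqref{plant} and \eqref{forms},
\[
\big\||G(z)|^{1/2}(\tilde H-H)|G(z)|^{1/2}\big\|\le K^CN^{-\eps/4}.
\]
The resolvent series gives $(\tilde H-z)^{-1}-G(z)=|G(z)|^{1/2}X|G(z)|^{1/2}$ with $\|X\|\le K^CN^{-\eps/4}$. The traces of this difference against $1$ and against $LP_0$ are at most $K^CN^{1-\eps/4}$ in modulus.

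Integrate over the circle. We find that $H$ has exactly one eigenvalue inside it, and that its value of $Lq_0$ differs by $o(1)$ from that of $\tilde\lambda$. The discs for different $\tilde\lambda$ are disjoint. At most $CK^{11}N^\eps$ isolated eigenvalues lie within $N^{-1+\eps}$ of $E$ or of an endpoint of $J$. This proves \eqref{stable}.

\medskip\noindent\textbf{Step 4} (Double counting).
Apply Lemma \ref{Lcost}, with $T(H,E)$ the indicator of the event that $E\in J_0$ is an isolated eigenvalue of $H$, $\|V\|\le4$, and $\cN'(H)\le n+N^{2\eps}$. On $\Omega$, the energies considered in Steps 2 and 3 have measure at least $K^{-12}$. By \eqref{detQ}, \eqref{pole} and \eqref{stable}, the left side of \eqref{cost} is at least
\[
K^{-C}W^2e^{-2p-I}\,\P(\Omega\cap\{\cN\le n\}).
\]

On the right side, $\Xi_k\le e^{CK^2}$ whenever $T\ne0$. So the exceptional set in Proposition \ref{P}(iii) contributes at most $e^{-c\sqrt N}$. Outside this set, the exponent in $\Xi_k$ equals
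\[
-\frac{\Lambda R^2}{q_0}-\frac{W^2}{R^2}\Big(3-2-\frac{E_*^2}4+o(1)\Big)\le-(2-o(1))\,p\,e^{-\sigma_k/2},\qquad\sigma_k=\log\frac{Lq_0(k)}s .
\]
Here we used \eqref{Z} and the inequality of arithmetic and geometric means. Since $q_0(k)\le Ke^{\sigma_k}/L$, we arrive at
\[
\P(\cN\le n)\le o(1)+K^C\frac{e^I}N\,\E\sum_k\exp\big(\sigma_k+2p-(2-o(1))pe^{-\sigma_k/2}\big)\,T(H,\lambda_k).
\]
The function $\sigma-2+2e^{-\sigma/2}$ is strictly convex, with minimum $0$ at $\sigma=0$. So for $|\sigma_k|>\eps/2$ the exponent is at most $p\sigma_k-c\eps^2p$. By \eqref{mom}, these terms contribute at most $K^CN^{-c\eps^2}=o(1)$.

Each remaining term has weight at most $N^{C\eps}$ and is counted by $\cN'$. By the definition of $T$, there are at most $(n+N^{2\eps})\one(\cN\ge1)$ of them. This proves the lemma. \qed

\section{Overlap estimates}\label{S6}

\subsection{Input from the loop hierarchy}

Let $H_t$ be the matrix Brownian motion with $H_0=0$ and $H_1\overset d=H$. Let $m$ be the Stieltjes transform of the semicircle law. For $x$ in the bulk put
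\[
m_x=m(x+i0),\qquad\eta=1-t,\qquad z_t^x=x+\eta m_x,\qquad G^x_t=(H_t-z_t^x)^{-1}.
\]
Let $\ell(\eta)=\min(\eta^{-1/2},L)$ and $A(\eta)=W\ell(\eta)\eta$. Fix $\eps_0>0$ and suppose that $\eta\ge N^{-1+\eps_0}$. By \eqref{cond}, $A(\eta)\ge\sqrt{N\eta}\ge N^{\eps_0/2}$. We use the following estimates for $G=G_t^x$, with $n,D$ fixed and $G_i\in\{G,G^*\}$:
\begin{align}
W^{-1}\tr P_aG-m_x&\prec A(\eta)^{-1},\qquad W^{-n}\tr\prod_{i=1}^nG_iP_{a_i}\prec A(\eta)^{1-n},\label{in1}\\
W^{-2}\tr GP_aG^*P_b-W^{-1}\big((1-tS)^{-1}\big)_{ab}&\prec A(\eta)^{-2}e^{-(|a-b|/\ell(\eta))^{1/2}}+N^{-D}.\label{in2}
\end{align}
These are \cite[Lemmas 2.18 and 2.19]{YY}. They require only that $A(\eta)$ be at least a positive power of $N$; see \cite[Theorems 5.1 and 5.2]{YaYi}, where any $W\ge N^c$ is allowed. By scaling \cite[Lemma 2.8]{YY}, they give the corresponding estimates for $(H-z)^{-1}$, with $\re z$ in the bulk and $N^{-1+\eps_0}\le\im z\le1$. We also use the propagator bound \cite[Lemma 2.14]{YY}
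\begin{equation}\label{prop}
W^{-1}\big|\big((1-\xi S)^{-1}\big)_{ab}\big|\le\frac{Ce^{-c|a-b|/\ell(|1-\xi|)}}{A(|1-\xi|)},\qquad|\xi|<1 .
\end{equation}

Taking $n$ large in \eqref{in1} gives $\|P_a(\im G)P_a\|\prec W/A(\eta)$. Any resolvent satisfies $|G(E+i\eta)|\le C+C\sum_{2^j\eta\le1}\im G(E+i2^j\eta)$, where $j\ge0$. Hence
\begin{equation}\label{abs}
\tr P_a|G|\prec W,\qquad\|P_a|G|P_a\|\prec W/A(\eta)
\end{equation}
for resolvents in the bulk at height comparable to $\eta$.

\subsection{Proof of Lemma \ref{Lover}}

Let $\Phi_t(x,y)=W^{-2}\max_a\tr|G_t^x|P_a|G_t^y|P_a$ and $d=|x-y|$. We show that $\Phi_t\prec1/A(d+\eta)$. We have $\sG(E)\le CN^{\eps_0}|G(E+i\eta)|$ for $\eta\asymp N^{-1+\eps_0}$, and $\eps_0$ is arbitrary. So this bound and \eqref{abs} prove the lemma.

Fix an open interval $\mathcal J$ with closure in $(-2,2)$. We find $c_1=c_1(\eps_0,\mathcal J)>0$ such that, for each $j\ge0$ and uniformly on compact subsets of $\mathcal J$,
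\begin{equation}\label{ind}
\Phi_t\prec\phi_t:=A(d+\eta)^{-1}+N^{-jc_1}A(\eta)^{-1}.
\end{equation}
A large $j$ then gives the claim. The case $j=0$ follows from \eqref{abs}. Assume \eqref{ind} for some $j$. Note that $\phi_t$ increases with $t$.

Let $G_1=G_t^x$. Let $G_2$ be $G_t^y$ or its adjoint, and let $\xi$ be $m_xm_y$ or $m_x\bar m_y$ accordingly. Put
\[
\cL_{ab}=W^{-2}\tr G_1P_aG_2P_b,\qquad\cK=W^{-1}\xi(1-t\xi S)^{-1},\qquad\Delta=\cL-\cK .
\]
It\^o's formula gives
\begin{equation}\label{ito}
d\Delta=W(\cK S\Delta+\Delta S\cK+\Delta S\Delta)\,dt+\mathcal E\,dt+d\mathsf M .
\end{equation}
Here $\mathcal E_{ab}=W^{-2}\tr G_1\mathsf DG_1P_aG_2P_b$ and $d\mathsf M_{ab}=-W^{-2}\tr G_1(dH_t)G_1P_aG_2P_b$, each together with the analogous term for $G_2$. The matrix $\mathsf D$ is $\sum_{a,b}P_aS_{ab}(W^{-1}\tr P_bG_1-m_x)$.

\emph{The error terms.} Write $G_i$ as $|G_i|$ times a commuting unitary matrix. By \eqref{in1} and the Cauchy--Schwarz inequality, $\mathcal E\prec\Phi_t/(\eta A(\eta))$. Next,
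\[
G_1P_aG_2P_bG_1=|G_1|^{1/2}X|G_1|^{1/2},\qquad\|X\|_\HS\le W^2\Phi_t .
\]
Put $\Pi_a=|G_1|^{1/2}P_a|G_1|^{1/2}$. Then $\|\Pi_a\|\prec W/A(\eta)$ by \eqref{abs}, and $\|\sum_a\Pi_a\|\le C/\eta$. The quadratic variation of the displayed martingale term therefore has rate
\[
W^{-5}\sum_{a',b'}S_{a'b'}\tr X^*\Pi_{a'}X\Pi_{b'}\prec\frac{\Phi_t^2}{\eta A(\eta)} .
\]
By the Burkholder--Davis--Gundy inequality, the last two terms of \eqref{ito}, integrated up to time $t$, are $O_\prec(N^{-\eps_0/4}\phi_t)$.

\emph{The initial time.} If $G_2=G_t^y$, start at $t_0=0$, where $\Delta=0$. In this case $|1-t\xi|\ge c$. If $G_2$ is the adjoint, start at $t_0=1-c_0d$, with $c_0$ small. In this case $|1-t\xi|\ge cd$, and we may assume $c_0d\ge N^{-1+\eps_0}$. To bound $\Delta_{t_0}$, consider
\[
W^{-2}\tr G(z)P_aG(z')P_b-W^{-1}\Big(\frac{m(z)m(z')}{1-m(z)m(z')S}\Big)_{ab}.
\]
Let $z$ and $\bar z'$ range over a rectangle above the bulk whose sides and distance to the real axis are comparable to $d$. Choose it to contain $t_0^{-1/2}z_{t_0}^x$ and $t_0^{-1/2}z_{t_0}^y$ well inside.

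The function above is holomorphic in $(z,z')$. It is $O_\prec(A(d)^{-1})$ everywhere, by \eqref{abs} and \eqref{prop}. By \eqref{in2} it is $O_\prec(A(d)^{-2})$ when $z'=\bar z$, that is, when the complex coordinates $(z+z')/2$ and $(z-z')/(2i)$ are real. Rescale by $d$, apply the two-constants theorem in each of these coordinates, and propagate along a bounded chain of polydiscs. This gives the bound $A(d)^{-1-c}$ well inside the domain. By scaling, $\Delta_{t_0}\prec N^{-c_1}\phi_{t_0}$ for some $0<c_1\le\eps_0/4$ that does not depend on $j$.

\emph{Closing the estimate.} In both cases \eqref{prop} gives $\int_{t_0}^1\|W\cK\|_{\infty\to\infty}dt\le C$ and $|\cK_{ab}|\le C/A(d)$. By \eqref{in2}, \eqref{prop} and the Cauchy--Schwarz inequality, $\Delta_{ab}$ is negligible for $|a-b|\ge N^{c_1/8}\ell(\eta)$. As long as $\|\Delta\|_{\max}\le N^{-c_1/2}\phi_t\le2N^{-c_1/2}/A(\eta)$, we therefore have
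\[
W\|\Delta S\Delta\|_{\max}\le N^{-c_1/4}\eta^{-1}\|\Delta\|_{\max}+N^{-10}.
\]
Gronwall's inequality and continuity in $t$ now give $\Delta_t\prec N^{-c_1}\phi_t$ for $t\ge t_0$. Combining the two choices of $G_2$, we obtain
\begin{equation}\label{imim}
W^{-2}\tr(\im G_t^x)P_a(\im G_t^y)P_a\prec A(d+\eta)^{-1}+N^{-(j+1)c_1}A(\eta)^{-1}.
\end{equation}
For $\eta\ge c_0d$ this bound follows from the case $j=0$.

It remains to replace the imaginary parts by absolute values. Let $c_2\le\frac14$ be small, depending on the distance from $x$ and $y$ to the boundary of $\mathcal J$. If $\eta\ge c_2d$, the case $j=0$ again suffices. Otherwise the spectral theorem gives
\[
|G_t^x|\le C\int_{|x'-x|\le c_2d}\frac{\im G_t^{x'}}{|x'-x|+\eta}\,dx'+C\,|H_t-\re z_t^x-ic_2d|^{-1},
\]
and the same bound holds for $y$. The product of the two integrals is controlled by \eqref{imim}, up to a factor $\log^2N$. Every other term is $O_\prec(1/A(d))$ by \eqref{abs}: use the operator norm for the resolvent at height $c_2d$ and the trace for the other factor. This proves \eqref{ind} for $j+1$. \qed

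\end{document}
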